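# The Parisi formula for vector spins has a unique minimizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auffinger and Chen proved that the Parisi formula for scalar spins has a unique minimizer. We prove this for vector spins, in every dimension, for every compactly supported spin distribution and every strictly convex covariance function. No perturbation, genericity or symmetry is assumed. For merely convex covariance functions we determine all minimizers. We also bound the distance from near-minimizers to the minimizer, and show that the minimizer depends on the model in a Hölder continuous way, with the optimal exponent 1/2. Uniqueness extends to Panchenko's formula with constrained self-overlap, which includes the balanced Potts spin glass.

## 1. Introduction

### 1.1 Setting

Let $\mathbb S$ be the space of symmetric $D\times D$ matrices, with $a\cdot b=\operatorname{tr}(ab)$, norm $|a|=(a\cdot a)^{1/2}$, positive semidefinite cone $\mathbb S_+$, and the associated order $\le$. Put $\mathbb I=\{a:0\le a\le I\}$.

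Let $\mathcal Q$ be the set of bounded, right-continuous, nondecreasing paths $[0,1)\to\mathbb S_+$. The subset $\mathcal Q_I$ of paths with values in $\mathbb I$ is compact in $L^1$ by Helly's theorem.

Fix a probability measure $P$ on the closed unit ball of $\mathbb R^D$. Any compactly supported distribution reduces to this case by scaling. A **model** is a triple $(\xi,r,\varphi)$ such that:

- $\xi$ is $C^3$ near $\mathbb I$, is convex on $\mathbb I$, and satisfies $0\le\nabla\xi(a)\le\nabla\xi(b)$ for $0\le a\le b\le I$;
- $r\in\mathcal Q$;
- $\varphi$ is a bounded Borel function on the unit ball (the external field).

The monotonicity of $\nabla\xi$ is automatic for spin glass covariance functions; see [8, §1.2]. The **size** of the model is $\operatorname{tr}\nabla\xi(I)+\operatorname{tr}r(1-)+\|\varphi\|_\infty$.

For $\Delta\in\mathbb S_+$, $m\in[0,1]$ and a standard Gaussian vector $z$, let
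$$S^m_\Delta f(x)=\frac1m\log\mathbb E\,e^{mf(x+\Delta^{1/2}z)},$$
read as $\mathbb Ef(x+\Delta^{1/2}z)$ when $m=0$. Suppose that $q\in\mathcal Q$ equals $q_j$ on $[m_{j-1},m_j)$, where $m_j=j/k$ and $1\le j\le k$. Set
$$\phi(x)=\log\int e^{x\cdot\tau-\frac12\tau\cdot q_k\tau+\varphi(\tau)}\,dP(\tau),\qquad
\Psi_\varphi(q)=\big(S^{m_0}_{q_1}S^{m_1}_{q_2-q_1}\cdots S^{m_{k-1}}_{q_k-q_{k-1}}\phi\big)(0).$$
Write $G_\varphi=-2\nabla\Psi_\varphi$, the gradient being taken in $L^2[0,1]$. Both $\Psi_\varphi$ and $G_\varphi$ extend to $\mathcal Q$ by $L^1$-continuity (Section 2). The **Parisi functional** is
$$\mathcal P(p)=\Psi_\varphi\big(r+\nabla\xi(p)\big)+\frac12\int_0^1\theta(p(u))\,du,\qquad p\in\mathcal Q_I,$$
where $\theta(a)=a\cdot\nabla\xi(a)-\xi(a)$. Put $F=\min\mathcal P$. The image of Lebesgue measure under a minimizer is called a Parisi measure.

For a centered Gaussian Hamiltonian $\mathcal H_N$ on $\mathbb R^{D\times N}$ with covariance $N\xi(\sigma\sigma'^{\top}/N)$, and for $r=0$, the Parisi formula states that
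$$\lim_{N\to\infty}\frac1N\,\mathbb E\log\int e^{\mathcal H_N(\sigma)-\frac N2\xi(\sigma\sigma^\top/N)+\sum_i\varphi(\sigma_i)}\,dP^{\otimes N}(\sigma)=F.$$
See [3, 4], and [8, Theorem 1.1], whose $f(t,q)$ is $-F$ for the model $(2t\xi,2q,0)$. A nonzero $r$ corresponds to an auxiliary ultrametric random field, so the spin glass itself is the case $r=0$. Our proofs do not use this formula.

### 1.2 Previous results

Take $D=1$, $P$ uniform on $\{\pm1\}$, $r=0$ and $\varphi(\tau)=h\tau$. Then $\mathcal P$ is, up to a constant, the functional minimized by Auffinger and Chen [1]. They proved that it is strictly convex in the measure, and hence has a unique minimizer; see also [2]. For $D\ge2$ the measures arising from monotone paths do not form a convex set, so that argument is unavailable. The best extensions known to us are the following.

- H.-B. Chen [5] proved convexity along a fixed matrix-valued curve.
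- For permutation-invariant models such as the Potts model, Bates and Sohn, H.-B. Chen, and Issa [6, 7] showed that the optimization can be restricted to invariant paths. Uniqueness is known within that class [7].
- Chen and Issa [8] proved uniqueness for vector spins when $\xi$ is strictly convex and superlinear and $r$ is uniformly increasing. Precisely, they require $r(0)=0$, $r(v)-r(u)\ge c(v-u)I$, and increments of bounded condition number. They leave open the case $r=0$, which they call "arguably the most interesting".
- Chen, Issa and Mourrat [9] proved uniqueness for multi-species models, where $\Psi$ is a sum of scalar functionals to which [1] applies. The spherical multi-species case is treated in [10].

### 1.3 New results

Let $\mathcal B_\xi(a,b)=\xi(a)-\xi(b)-\nabla\xi(b)\cdot(a-b)\ge0$.

**Theorem 1 (uniqueness).** For every model there is exactly one $p^*\in\mathcal Q_I$ that minimizes $\mathcal P$ and satisfies $p^*=G_\varphi(r+\nabla\xi(p^*))$. There is $c>0$, depending on $P$ and the model, such that
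$$\mathcal P(p)-\mathcal P(p^*)\ge c\left(\int_0^1\mathcal B_\xi\big(p^*(u),p(u)\big)\,du\right)^3\qquad\text{for all }p\in\mathcal Q_I.\tag{1}$$
The minimizers of $\mathcal P$ are exactly the paths $p$ with $\nabla\xi(p)=\nabla\xi(p^*)$. In particular, if $\xi$ is strictly convex on $\mathbb I$, the Parisi measure is unique.

For a path $a$, let $\|a\|_{BV}$ be $|a(0)|$ plus the total variation of $a$, and let
$$\|a\|_*=\sup_u\Big|\int_u^1a\Big|.$$
By compactness, $\|\cdot\|_*$ induces the $L^1$ topology on $\mathcal Q_I$. The distance between two models is
$$d=\|\nabla\xi-\nabla\tilde\xi\|_{C^1(\mathbb I)}+\|r-\tilde r\|_{BV}+\|\varphi-\tilde\varphi\|_\infty .$$

**Theorem 2 (sharp stability).** There is $C=C(P,R)$ such that any two models of size at most $R$ satisfy
$$\|p^*-\tilde p^*\|_*\le C\,d^{1/2}.$$
The exponent $1/2$ cannot be increased. If $\varphi=\tilde\varphi$, then also
$$\Big|\tilde F-F+\frac12\int_0^1\big[p^*\cdot(\tilde r-r)+(\tilde\xi-\xi)(p^*)\big]\,du\Big|\le C\,d^{3/2}.$$

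Next let $\mathcal C=\operatorname{conv}\{\tau\tau^\top:\tau\in\operatorname{supp}P\}$ and fix $Q\in\mathcal C$. For $\Lambda\in\mathbb S$ put $\varphi_\Lambda(\tau)=\varphi(\tau)+\Lambda\cdot(\tau\tau^\top-Q)$. Let $\mathcal P_Q(\Lambda,\cdot)$ be the Parisi functional of $(\xi,r,\varphi_\Lambda)$. For $r=0$ and $\varphi=0$, the function $\mathcal P_Q+\frac12\xi(Q)$ is Panchenko's functional [3] at self-overlap $Q$, with Lagrange multiplier $\Lambda-\frac12\nabla\xi(Q)$.

**Theorem 3 (constrained self-overlap).** Let $Q$ lie in the relative interior of $\mathcal C$. Then $\mathcal P_Q$ attains its infimum on $\mathbb S\times\{p\in\mathcal Q:p\le Q\}$, and all minimizers $(\Lambda,p)$ have the same $\nabla\xi(p)$. If $\xi$ is strictly convex, they all have the same $p$.

For strictly convex $\xi$, it follows that the optimal path in Theorems 1 and 3 inherits every orthogonal symmetry of the data. For example, take the balanced Potts spin glass: $P$ is uniform on the standard basis, $\xi(a)=\beta^2|a|^2$ and $Q=I/D$. At no temperature does it have an optimal path that breaks color symmetry. We make no claim about the outer supremum over $Q$ in Panchenko's formula.

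### 1.4 Method

We write the Hessian of $\Psi$ as a negative local term plus a sum of squares (Section 2). The local term is the "replicon" term of de Almeida and Thouless [11].

We then smooth the fixed-point equation in the variable $u$, pinning the path at both ends. This device is borrowed from spatial coupling in coding theory [12]. The increments of *any* solution of the smoothed equation form a positive strict supersolution for the replicon operator. A Perron–Frobenius argument shows that every solution is quantitatively nondegenerate (Section 3). Continuation then gives uniqueness for the smoothed equation, with estimates that survive the removal of the smoothing (Sections 4 and 5).

## 2. The Hessian of $\Psi$

Identify $\mathbb H=\mathbb S^k$ with step paths, with inner product $\langle a,b\rangle=\frac1k\sum_ja_j\cdot b_j$. Summation by parts shows that $\|\cdot\|_{BV}$ and $\|\cdot\|_*$ are dual norms on $\mathbb H$. Also $\|a\|_1\le\|a\|_\infty\le\|a\|_{BV}$.

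We order $\mathbb H$ by the cone $\mathbb H_+=\mathbb S_+^k$, and put $\mathbf I=(I,\dots,I)$. An operator on $\mathbb H$ is **doubly positive** if it is symmetric, is positive semidefinite, and maps $\mathbb H_+$ into itself. We call $q\in\mathbb H$ **strictly increasing** if $q_1$ and all $q_j-q_{j-1}$, $j\ge2$, are positive definite.

In Sections 2 and 3 we take $q\in\mathbb H\cap\mathcal Q$ with $\operatorname{tr}q_k\le R$, and $\|\varphi\|_\infty\le R$. **Constants $c,C>0$ depend only on $P$ and $R$, and never on $k$.**

### 2.1 The diffusion

The diffusion and martingale identities in this subsection are those of [1], in their vector form [5].

Choose any $q_0$ with $0\le q_0\le q_1$, and put $\Delta_j=q_j-q_{j-1}$ for $1\le j\le k$. Let $\Phi(k,\cdot)=\phi$. For $s\in[j-1,j)$ set
$$\Sigma=\Delta_j,\qquad m=m_{j-1},\qquad\Phi(s,\cdot)=S^m_{(j-s)\Delta_j}\Phi(j,\cdot).$$
Then $\int_0^k\operatorname{tr}\Sigma\,ds\le R$, and between integer times
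$$\partial_s\Phi+\tfrac12\Sigma\cdot\nabla^2\Phi+\tfrac m2\nabla\Phi\cdot\Sigma\nabla\Phi=0.\tag{2}$$
For fixed $k$, all spatial derivatives of $\Phi$ of positive order are bounded, by induction on $j$. Let
$$dX_s=m\Sigma\nabla\Phi(s,X_s)\,ds+\Sigma^{1/2}dW_s,\qquad X_0\sim N(0,q_0),$$
with filtration $(\mathcal F_s)$ and space-time generator $\mathcal L=\partial_s+\frac12\Sigma\cdot\nabla^2+m\nabla\Phi\cdot\Sigma\nabla$. Since $m_0=0$, we have $\Psi_\varphi(q)=\mathbb E\Phi(0,X_0)$. Put
$$M_s=\nabla\Phi(s,X_s),\qquad H_s=\nabla^2\Phi(s,X_s),\qquad G_j=\mathbb E\,M_jM_j^\top.$$
Let $\nu$ be the random probability measure proportional to $e^{X_k\cdot\tau-\frac12\tau\cdot q_k\tau+\varphi(\tau)}dP(\tau)$. Its mean is $M_k$ and its covariance is $H_k$.

Let $\Pi$ be the orthogonal projection onto the range of the covariance matrix of $P$, and let $\omega(x)=e^{-2\sqrt{1+|x|^2}}$. Define operators on $\mathbb S$ by
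$$T_sb=\mathbb E[H_sbH_s],\qquad U_sb=\mathbb E[\omega(X_s)H_sbH_s].$$
They act on $\mathbb H$ by $(Ta)_j=T_ja_j$ and $(Ua)_j=U_ja_j$. The operators $T$, $U$ and $T-U$ are doubly positive.

**Lemma 4.** We have $|M_s|\le1$ and $c\,\omega(X_s)\Pi\le H_s\le\Pi$. Moreover, for $s\in[j-1,j]$ and $b\in\mathbb S$,
$$b\cdot U_sb\ge c|\Pi b\Pi|^2,\qquad\|T_s-T_j\|+\|U_s-U_j\|\le C|\Delta_j|,\tag{3}$$
$$G_j-G_{j-1}=\int_{j-1}^jT_s\Delta_j\,ds.\tag{4}$$

*Proof.* Differentiating (2) gives $\mathcal L\nabla\Phi=0$ and $\mathcal L\nabla^2\Phi=-m\nabla^2\Phi\,\Sigma\,\nabla^2\Phi$. Thus
$$dM=H\Sigma^{1/2}dW,\qquad dH=-mH\Sigma H\,ds+d(\text{martingale}).\tag{5}$$
This gives $|M|\le1$ and (4). Since $0\le m\le1$, it also gives
$$\mathbb E[H_k\mid\mathcal F_s]\le H_s\le\mathbb E[H_k+M_kM_k^\top\mid\mathcal F_s]\le I.$$
Translating $x$ by a vector in $\ker\Pi$ changes $\Phi(s,x)$ by a constant. Hence $H_s=\Pi H_s\Pi$, and $H_s\le\Pi$.

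Since $d\nu/dP\ge c\,\omega(X_k)$, every bounded $f$ satisfies
$$\operatorname{Var}_\nu f\ge c\,\omega(X_k)\operatorname{Var}_Pf.\tag{6}$$
In particular $H_k\ge c\,\omega(X_k)\Pi$. We also have
$$|\nabla\omega|\le C\omega,\qquad|\mathcal L\omega|\le C(\operatorname{tr}\Sigma)\,\omega.\tag{7}$$
Therefore $\mathbb E[\omega(X_k)\mid\mathcal F_s]\ge c\,\omega(X_s)$, which proves the lower bound on $H_s$. It follows that $b\cdot U_sb\ge c\,\mathbb E[\omega(X_s)^3]\,|\Pi b\Pi|^2$. Since $\mathbb E|X_s|\le C$, Jensen's inequality gives the first part of (3).

The bounds on $H$ hold for the diffusion started from any $(s,x)$, so $0\le\nabla^2\Phi\le I$ everywhere. One more differentiation of (2) gives $|\mathcal L\nabla^3\Phi|\le C(\operatorname{tr}\Sigma)|\nabla^3\Phi|$. Since $|\nabla^3\phi|\le C$, Itô's formula and Gronwall's inequality give $|\nabla^3\Phi|\le C$. By (5) and (7), the drifts of $HbH$ and $\omega(X)HbH$ are then bounded by $C|b|\operatorname{tr}\Sigma$. This proves the second part of (3). ∎

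### 2.2 A sum of squares

From here to the end of Section 3, unless stated otherwise, $q$ is strictly increasing and $\Delta_1$ is positive definite. For bounded $\eta$, the map $(t,q)\mapsto\Psi_{\varphi+t\eta}(q)$ is smooth near such $q$.

**Proposition 5.** For $a\in\mathbb H$ and bounded $\eta$,
$$\Psi_{\varphi+\varepsilon\eta}(q+\varepsilon a)=\Psi_\varphi(q)+\varepsilon\Big(\mathbb E\!\int\!\eta\,d\nu-\frac12\langle G,a\rangle\Big)+\frac{\varepsilon^2}4\big(\mathcal N(a,\eta)-\langle a,Ta\rangle\big)+O(\varepsilon^3),\tag{8}$$
where $\mathcal N$ is the nonnegative quadratic form
$$\mathcal N(a,\eta)=2\,\mathbb E\Big[\operatorname{Var}_\nu(\eta-Y_k\cdot\tau)+\int_0^km\,\big|\Sigma^{1/2}(Z_s-H_sY_s)\big|^2ds\Big].\tag{9}$$
Here $Y_s=\frac1k\sum_{1\le j\le s}a_jM_j$, and $Z$ is a process depending linearly on $(a,\eta)$. Moreover,
$$\mathcal N(a,\eta)\le C(\|a\|_1+\|\eta\|_\infty)^2.\tag{10}$$

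*Proof.* We work with smooth functions of $(\varepsilon,x)$ whose derivatives of positive order are bounded. Write $\equiv$ for agreement up to second order at $\varepsilon=0$. All operators below preserve this class and this relation.

**Step 1: moving the perturbation to integer times.** For $b\in\mathbb S$ put
$$\Gamma(f,g)=\nabla f\cdot b\nabla g,\qquad V_m(f)=\tfrac12b\cdot\nabla^2f+\tfrac m2\Gamma(f,f).$$
The derivative of $V_m$ at $f$ is $V_m'g=\frac12b\cdot\nabla^2g+m\Gamma(f,g)$. Define
$$\hat S^m_{\varepsilon b}f=f+\varepsilon V_m(f)+\tfrac{\varepsilon^2}2V_m'V_m(f).$$
Conjugate by $f\mapsto e^{mf}$, or do nothing if $m=0$. Then $S^m_\Delta$ becomes Gaussian convolution, and $\hat S^m_{\varepsilon b}$ agrees to second order with the formal series $\exp(\frac\varepsilon2b\cdot\nabla^2)$. Hence, with $a_0=0$,
$$S^{m_{j-1}}_{\Delta_j+\varepsilon(a_j-a_{j-1})}\equiv\hat S^{m_{j-1}}_{-\varepsilon a_{j-1}}\,S^{m_{j-1}}_{\Delta_j}\,\hat S^{m_{j-1}}_{\varepsilon a_j}.$$
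Likewise, replacing $q_k$ by $q_k+\varepsilon a_k$ in $\phi$ amounts to applying $\hat S^1_{-\varepsilon a_k}$. So, to second order, the perturbation of $q$ inserts the operator
$$\mathcal I_j=\hat S^{m_{j-1}}_{\varepsilon a_j}\hat S^{m_j}_{-\varepsilon a_j}$$
into the unperturbed recursion at each time $j=1,\dots,k$.

Take $b=a_j$, $m=m_j$ and $\bar m=m_{j-1}=m-1/k$. Expanding, with everything evaluated at $f$,
$$\mathcal I_jf\equiv f-\varepsilon(V_m-V_{\bar m})+\tfrac{\varepsilon^2}2\big[(V_m'-V_{\bar m}')V_m-V_{\bar m}'(V_m-V_{\bar m})\big].$$
We have $V_m-V_{\bar m}=\frac1{2k}\Gamma(f,f)$, and the bracket equals
$$\frac1{2k}\Gamma(f,b\cdot\nabla^2f)-\frac1{4k}\,b\cdot\nabla^2\Gamma(f,f)+\frac1{2k^2}\Gamma(f,\Gamma(f,f)).$$
Now use Bochner's identity $b\cdot\nabla^2\Gamma(f,f)=2\Gamma(f,b\cdot\nabla^2f)+2\operatorname{tr}[(b\nabla^2f)^2]$. It gives
$$\mathcal I_jf\equiv f-\frac\varepsilon{2k}\nabla f\cdot a_j\nabla f+\frac{\varepsilon^2}2\Big[\frac1{k^2}\,a_j\nabla f\cdot(\nabla^2f)\,a_j\nabla f-\frac1{2k}\operatorname{tr}[(a_j\nabla^2f)^2]\Big].\tag{11}$$

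**Step 2: the variations.** Write the output of the recursion with insertions as $\Phi+\varepsilon v+\frac{\varepsilon^2}2w$, taken right-continuous in $s$. At the terminal time,
$$v(k,X_k)=\int\eta\,d\nu,\qquad w(k,X_k)=\operatorname{Var}_\nu\eta.$$
Between integer times, (2) gives $\mathcal Lv=0$ and $\mathcal Lw=-m\nabla v\cdot\Sigma\nabla v$.

Put $Z_s=\nabla v(s,X_s)$ and $\beta_j=a_jM_j/k$. By (11), at the point $X_j$,
$$v(j-)=v(j)-\tfrac12M_j\cdot\beta_j,$$
$$w(j-)=w(j)-2Z_j\cdot\beta_j+\beta_j\cdot H_j\beta_j-\tfrac1{2k}\operatorname{tr}[(a_jH_j)^2].$$
Itô's formula identifies the first derivative $\mathbb Ev(0,X_0)$ with the coefficient of $\varepsilon$ in (8). It also shows that the second derivative is
$$\mathbb Ew(0,X_0)=-\tfrac12\langle a,Ta\rangle+\mathbb E\Big[\operatorname{Var}_\nu\eta+\int_0^km|\Sigma^{1/2}Z|^2ds+\sum_j\big(\beta_j\cdot H_j\beta_j-2Z_j\cdot\beta_j\big)\Big].\tag{12}$$

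**Step 3: completing the square.** Differentiating $\mathcal Lv=0$ shows that $Z$ has drift $-mH\Sigma Z$. By (11), its jumps are $Z_j-Z_{j-}=H_j\beta_j$. Also $Z_k=\operatorname{Cov}_\nu(\tau,\eta)$.

Let $J=2Z\cdot Y-Y\cdot HY$, so that $J_0=0$. By (5), the drift of $J$ is
$$m|\Sigma^{1/2}(Z-HY)|^2-m|\Sigma^{1/2}Z|^2,$$
and its jump at time $j$ is $2Z_j\cdot\beta_j-\beta_j\cdot H_j\beta_j$. So the last expectation in (12) equals
$$\mathbb E\Big[\operatorname{Var}_\nu\eta-J_k+\int_0^km|\Sigma^{1/2}(Z-HY)|^2ds\Big].$$
Since $\operatorname{Var}_\nu\eta-J_k=\operatorname{Var}_\nu(\eta-Y_k\cdot\tau)$, this proves (8) and (9).

Finally, $|Y_s|\le\|a\|_1$, and
$$Z_s=\mathbb E\Big[Z_k-\sum_{j>s}H_j\beta_j+\int_s^kmH\Sigma Z\,\Big|\,\mathcal F_s\Big].$$
Gronwall's inequality gives $\|Z_s\|_\infty\le C(\|a\|_1+\|\eta\|_\infty)$, and (10) follows. ∎

In particular $G_\varphi(q)=(G_1,\dots,G_k)\in\mathcal Q_I$. Write $\mathcal N(\,\cdot\,;\,\cdot\,)$ for the bilinear form of $\mathcal N$, and define $n=n(a,\eta)\in\mathbb H$ by
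$$\langle n,b\rangle=\mathcal N(a,\eta;b,0)\qquad(b\in\mathbb H).$$
By (8), (10) and Cauchy–Schwarz,
$$\frac d{d\varepsilon}\Big|_{\varepsilon=0}G_{\varphi+\varepsilon\eta}(q+\varepsilon a)=Ta-n,\qquad\|n\|_\infty\le C\,\mathcal N(a,\eta)^{1/2}.\tag{13}$$

**Extension to $\mathcal Q$.** By Girsanov's theorem, the law of $X_j$ given $X_{j-1}$ is $N(X_{j-1},\Delta_j)$ tilted by $e^{m_{j-1}\Phi(j,\cdot)}$. So $\Psi_\varphi$ and $(G_1,\dots,G_k)$ do not depend on $q_0$ and are continuous on all of $\mathbb H\cap\mathcal Q$. Refining the grid only inserts zero increments, and changes neither $\Psi_\varphi(q)$ nor the path $G_\varphi(q)$.

By (8), $\Psi_\varphi$ is $\frac12$-Lipschitz in $L^1$. By (10) and (13), $G_\varphi$ is $C$-Lipschitz in $L^1$ on $\{\operatorname{tr}q\le R\}$. Both therefore extend to $\mathcal Q$, with the same bounds.

### 2.3 A lower bound for $\mathcal N$

For $a\in\mathbb H$ put
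$$K_j=\frac1k\sum_{i\ge j}\Pi a_i\Pi,\qquad K_{k+1}=0,\qquad\kappa=\max_j|K_j|=\|\Pi a\Pi\|_*.$$

**Lemma 6.** $\displaystyle\sum_jK_j^2\cdot U_j\Delta_j\le C\,\mathcal N(a,\eta)+C\kappa^2\sum_j|\Delta_j|^2.$

*Proof.* Project $\eta$ in $L^2(P)$ onto the centered linear functions. This gives a vector $h$ in the range of $\Pi$ such that $\operatorname{Var}_P(\eta-x\cdot\tau)\ge c|\Pi x-h|^2$ for all $x\in\mathbb R^D$. Let
$$\bar Y_s=\mathbb E[\Pi Y_k\mid\mathcal F_s]-h,\qquad\gamma(s)=\mathbb E\big[\omega(X_s)|\bar Y_s|^2\big].$$
By (6) and (9), $\gamma(k)\le C\mathcal N(a,\eta)$.

On $(j-1,j)$, (5) gives $d\bar Y=\sigma\,dW$ with $\sigma=K_jH_s\Delta_j^{1/2}$. By Itô's formula, (7) and Young's inequality,
$$\gamma'=\mathbb E\big[\omega|\sigma|^2+2\bar Y\cdot\sigma\Sigma^{1/2}\nabla\omega+|\bar Y|^2\mathcal L\omega\big]\ge\tfrac12\mathbb E[\omega|\sigma|^2]-C(\operatorname{tr}\Sigma)\gamma.$$
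Hence $\int_0^k\mathbb E[\omega|\sigma|^2]\,ds\le C\gamma(k)$. Since $\mathbb E[\omega|\sigma|^2]=K_j^2\cdot U_s\Delta_j$, the lemma follows from (3). ∎

## 3. Coercivity from a positive supersolution

Let $\Delta=(\Delta_1,\dots,\Delta_k)\in\mathbb H_+$. In this section we assume that $A$ is doubly positive, $\lambda\in(0,1]$, and
$$\Delta\ge AT\Delta+\frac\lambda k\,\mathbf I,\qquad\sum_j|\Delta_j|^2\le\sqrt\lambda.\tag{14}$$
The constants will not depend on $A$ or $\lambda$. Given $(a,\eta)$, set
$$E_0=\langle a,Ta\rangle-\langle Ta,ATa\rangle,\qquad E=E_0+\mathcal N(a,\eta).$$

**Proposition 7.** We have $E_0\ge0$ and
$$\|Ta\|_*+\|n(a,\eta)\|_*\le C\lambda^{-1/4}E^{1/2}.$$

*Proof.* **Step 1: the spectral radius.** The operator $AT$ preserves order. Iterating (14) gives
$$\sum_{i\ge0}(AT)^i\mathbf I\le\frac k\lambda\,\Delta.\tag{15}$$
Every element of $\mathbb H$ lies between two multiples of $\mathbf I$, so $(AT)^i\to0$. The positive semidefinite operator $\tilde A=T^{1/2}AT^{1/2}$ has the same nonzero eigenvalues as $AT$. Hence $\|\tilde A\|<1$, and
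$$E_0=\langle T^{1/2}a,(1-\tilde A)T^{1/2}a\rangle\ge0.$$

**Step 2: a dual estimate.** We claim that for all $b\in\mathbb H$,
$$\langle b,Ua\rangle^2\le\frac{E_0}\lambda\sum_jb_j^2\cdot U_j\Delta_j.\tag{16}$$
For every $x\in\mathbb H$ we have $\langle Ub,x\rangle^2\le\langle b,Ub\rangle\langle x,Tx\rangle$. So $Ub=T^{1/2}\zeta$ for some $\zeta$ with $\langle\zeta,\zeta\rangle\le\langle b,Ub\rangle$. By Cauchy–Schwarz and the Neumann series,
$$\langle b,Ua\rangle^2\le E_0\,\langle\zeta,(1-\tilde A)^{-1}\zeta\rangle\le E_0\,\langle b,\mathcal Rb\rangle,\qquad\mathcal R=U+\sum_{i\ge0}U(AT)^iAU.$$
The operator $\mathcal R$ is symmetric and preserves $\mathbb H_+$. Since $U\mathbf I\le T\mathbf I$, (15) gives
$$\mathcal R\mathbf I\le U\sum_{i\ge0}(AT)^i\mathbf I\le\frac k\lambda\,U\Delta.$$

Diagonalize each entry of $b$ to write $b=\sum_\alpha t_\alpha e_\alpha$, where the $e_\alpha\in\mathbb H_+$ are mutually orthogonal projections with sum $\mathbf I$. The numbers $\langle e_\alpha,\mathcal Re_{\alpha'}\rangle$ are nonnegative and symmetric in $\alpha,\alpha'$. Using $2t_\alpha t_{\alpha'}\le t_\alpha^2+t_{\alpha'}^2$, as in the Schur test, we get
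$$\langle b,\mathcal Rb\rangle\le\langle b^2,\mathcal R\mathbf I\rangle\le\frac1\lambda\sum_jb_j^2\cdot U_j\Delta_j.$$
This proves (16).

**Step 3: testing against the primitive of $a$.** Fix $i$ and take $b_j=K_j\mathbf 1_{j\ge i}$. Since $U_ja_j=U_j(\Pi a_j\Pi)$ and $U_j$ is positive semidefinite,
$$\begin{aligned}\langle b,Ua\rangle&=\sum_{j\ge i}K_j\cdot U_j(K_j-K_{j+1})\\&\ge\frac12\sum_{j\ge i}\big(K_j\cdot U_jK_j-K_{j+1}\cdot U_jK_{j+1}\big)\\&=\frac12K_i\cdot U_iK_i+\frac12\sum_{j>i}K_j\cdot(U_j-U_{j-1})K_j\\&\ge c|K_i|^2-C\sum_{j>i}|\Delta_j|\,|K_j|^2.\end{aligned}$$
The last line uses (3).

Put $e=\lambda^{-1/2}E$. By (16), Lemma 6 and (14), the left side is at most $C(e^2+e\kappa^2)^{1/2}$, for every $i$. Since $\sum_j|\Delta_j|\le R$, the discrete Gronwall inequality gives $\kappa^4\le C(e^2+e\kappa^2)$. Hence $\kappa^2\le Ce$.

By (3), $\|Tb\|_{BV}\le C\|b\|_{BV}$ for every $b\in\mathbb H$. Therefore
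$$|\langle b,Ta\rangle|=|\langle Tb,\Pi a\Pi\rangle|\le C\|b\|_{BV}\,\kappa,$$
so $\|Ta\|_*\le C\kappa$. The bound on $n$ follows from (13) and $\mathcal N\le E$. ∎

**Corollary 8.** Suppose that $y=Ta-n(a,\eta)$ and $a=g+Ay$. Then
$$\|y\|_*\le C\lambda^{-1/2}(\|g\|_{BV}+\|\eta\|_\infty).\tag{17}$$
If $g=0$, then also
$$\mathcal N(a,\eta;0,\eta)\ge c\sqrt\lambda\,\|y\|_*^2.\tag{18}$$

*Proof.* Pair the identity $g=a-A(Ta-n)$ with $Ta+n$, and add $\mathcal N(a,\eta;0,\eta)$ to both sides. This gives
$$\langle g,Ta\rangle+\mathcal N(a,\eta;g,\eta)=E+\langle n,An\rangle\ge E.$$
By Proposition 7 and (10), the left side is at most $C\lambda^{-1/4}E^{1/2}(\|g\|_{BV}+\|\eta\|_\infty)$. Both claims now follow from $\|y\|_*\le C\lambda^{-1/4}E^{1/2}$. ∎

## 4. The smoothed problem

Let $\ell=\lceil k^{3/4}\rceil$. Extend $p\in\mathbb H\cap\mathcal Q_I$ by
$$p_j=0\quad(j\le0),\qquad p_j=I\quad(j>k).$$
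The extended sequence is nondecreasing. Define
$$\hat p_i=\frac1\ell\sum_{i-\ell<j\le i}p_j,\qquad\Xi(p)=\frac1k\sum_{i=1}^{k+\ell-1}\xi(\hat p_i),\qquad\rho_j(p)=\frac1\ell\sum_{i=j}^{j+\ell-1}\nabla\xi(\hat p_i)\quad(0\le j\le k).$$
Then $\nabla\Xi=(\rho_1,\dots,\rho_k)$. The Hessian $A=\nabla^2\Xi(p)$ is given by
$$(Ay)_j=\frac1{\ell^2}\sum_{i=j}^{j+\ell-1}\nabla^2\xi(\hat p_i)\sum_{i-\ell<j'\le i}y_{j'},\tag{19}$$
where $y$ is extended by zero.

For $x\in\mathbb I$, the operator $\nabla^2\xi(x)$ is positive semidefinite and preserves $\mathbb S_+$. This holds in the interior of $\mathbb I$ by our assumptions, and on the boundary by continuity. So $A$ is doubly positive. By telescoping,
$$0\le\rho_0\le\dots\le\rho_k\le\nabla\xi(I),\qquad\rho_j-\rho_{j-1}\le\ell^{-1}\nabla\xi(I).\tag{20}$$
Since $\sum_i|\hat p_i-\hat p_{i-1}|\le D$, we also have
$$\|\nabla\Xi(p)\|_{BV}\le C\|\nabla\xi\|_{C^1(\mathbb I)}.\tag{21}$$
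This last bound needs no convexity or monotonicity, so it applies to differences $\tilde\xi-\xi$.

Let $\mathcal D_k(R,L)$ be the set of **data** $(\xi,r,\varphi)$ in which $\xi$ and $\varphi$ are as in a model, $r=(r_0,\dots,r_k)\in\mathbb S_+^{k+1}$, and
$$\operatorname{tr}\nabla\xi(I)+\operatorname{tr}r_k+\|\varphi\|_\infty\le R,\qquad\|\xi\|_{C^3(\mathbb I)}\le L,\qquad k^{-5/4}I\le r_j-r_{j-1}\le\frac L\ell I.$$
This set is convex. We also regard $r$ as the step path $(r_1,\dots,r_k)$. The **slope** of a datum is the largest $\lambda\le1$ such that $r_j-r_{j-1}\ge\frac\lambda kI$ for all $j$. Thus $\lambda\ge k^{-1/4}$.

A **solution** is a pair $(q,p)\in\mathbb H^2$, with $q$ strictly increasing, such that
$$p=G_\varphi(q),\qquad q=r+\nabla\Xi(p).\tag{22}$$
Throughout this section we assume $k\ge k_0(P,R,L)$, increasing $k_0$ finitely many times. Constants $c_L,C_L$ may depend on $L$ as well as on $P$ and $R$.

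**Lemma 9.** Let $(q,p)$ be any solution for a datum of slope $\lambda$. Take $q_0=r_0+\rho_0(p)$ and $A=\nabla^2\Xi(p)$. Then (14) holds with $\lambda/2$ in place of $\lambda$.

*Proof.* By (20), we have $q_0\ge0$, $\operatorname{tr}q_k\le R$, and $\frac\lambda kI\le\Delta_j\le\frac{C_L}\ell I$ for $1\le j\le k$.

Let $\delta=(p_j-p_{j-1})_{1\le j\le k}$, where $p_0=0$. Since $G_0\ge0$, (3) and (4) give
$$\delta\ge T\Delta-C_L\ell^{-2}\mathbf I.$$
Next, $0\le\hat p_i-\hat p_{i-1}\le I/\ell$. Taylor's formula therefore gives
$$\begin{aligned}\rho_j-\rho_{j-1}&=\frac1\ell\sum_{i=j}^{j+\ell-1}\big(\nabla\xi(\hat p_i)-\nabla\xi(\hat p_{i-1})\big)\\&\ge\frac1{\ell^2}\sum_{i=j}^{j+\ell-1}\nabla^2\xi(\hat p_i)\sum_{i-\ell<j'\le i}(p_{j'}-p_{j'-1})-C_L\ell^{-2}I\\&\ge(A\delta)_j-C_L\ell^{-2}I.\end{aligned}$$
In the last step we discarded the nonnegative increment $p_{k+1}-p_k$.

By (19), $A\mathbf I\le C_L\mathbf I$. Combining these bounds with (22) gives
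$$\Delta\ge AT\Delta+\Big(\frac\lambda k-\frac{C_L}{\ell^2}\Big)\mathbf I,\qquad\sum_j|\Delta_j|^2\le\frac{C_Lk}{\ell^2}.$$
Since $k/\ell^2\le k^{-1/2}$ and $\lambda\ge k^{-1/4}$, the lemma follows for large $k$. ∎

**Lemma 10.** Every datum in $\mathcal D_k(R,L)$ has exactly one solution. It is $C^1$ along each line segment of data.

*Proof.* At a solution, the derivative of the map $q\mapsto q-r-\nabla\Xi(G_\varphi(q))$ is
$$a\mapsto a-A\big(Ta-n(a,0)\big).$$
Suppose $a$ is in its kernel. By Lemma 9, we may apply (17) with $g=0$ and $\eta=0$. This gives $y=0$, and so $a=Ay=0$. Thus every solution is nondegenerate.

All solutions lie in the compact set where $q_1\ge k^{-5/4}I$, all increments are at least $k^{-5/4}I$, and $\operatorname{tr}q_k\le R$. This set is contained in the open set of strictly increasing paths. By compactness and the implicit function theorem, along any segment of data the number of solutions is finite and constant, and the solutions form $C^1$ branches.

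Join $(\xi,r,\varphi)$ to $(0,r,\varphi)$. The latter datum has exactly one solution, with $q=r$. ∎

For $x\in\mathbb H\cap\mathcal Q_I$ define
$$\Theta(x)=\langle x,\nabla\Xi(x)\rangle-\Xi(x),\qquad\mathcal P_k(x)=\Psi_\varphi(r+\nabla\Xi(x))+\tfrac12\Theta(x).$$
At the solution, put
$$F_k=\mathcal P_k(p)=\Psi_\varphi(q)+\tfrac12\langle p,q-r\rangle-\tfrac12\Xi(p).$$
By (22), the last expression is stationary in both $q$ and $p$. So along a segment of data with velocity $(\dot\xi,\dot r,\eta)$,
$$\dot F_k=-\tfrac12\langle p,\dot r\rangle-\tfrac12\dot\Xi(p)+\partial_\eta\Psi_\varphi(q).\tag{23}$$
Here $\dot\Xi$ is built from $\dot\xi$, and $\partial_\eta$ is the derivative in $\varphi$ in the direction $\eta$.

Differentiating (22) and using (13), we see that the equations in Corollary 8 hold with
$$a=\dot q,\qquad y=\dot p,\qquad g=\dot r+\nabla\dot\Xi(p).\tag{24}$$

**Lemma 11.** The solutions for two data in $\mathcal D_k(R,L)$ at distance $d$ satisfy $\|p-\tilde p\|_*\le Cd^{1/2}$, where $C=C(P,R)$.

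*Proof.* Since $\|p-\tilde p\|_*\le2$, we may assume $d\le1$. Let $\iota_j=\frac jkI$ and fix $\mu_0\in(0,1]$. Join the two data by three segments:

1. add $\mu\iota$ to $r$, with $\mu$ increasing from $0$ to $\mu_0$;
2. move to $(\tilde\xi,\tilde r+\mu_0\iota,\tilde\varphi)$;
3. decrease $\mu$ back to $0$.

All three lie in $\mathcal D_k(R+D,L+1)$. After $\mu\iota$ is added, the slope is at least $\mu$. By Lemma 9, (17), (21) and (24),
$$\|p-\tilde p\|_*\le C\int_0^{\mu_0}\mu^{-1/2}d\mu+C\mu_0^{-1/2}d.$$
Take $\mu_0=d$, or let $\mu_0\to0$ if $d=0$. ∎

Let $\mathcal B_\Xi(x',x)=\Xi(x')-\Xi(x)-\langle\nabla\Xi(x),x'-x\rangle\ge0$.

**Lemma 12.** The solution satisfies
$$\mathcal P_k(x)-\mathcal P_k(p)\ge c_L\,\mathcal B_\Xi(p,x)^3\qquad\text{for all }x\in\mathbb H\cap\mathcal Q_I.$$

*Proof.* We use a deterministic analogue of Guerra's interpolation [13]. By (20), the data
$$\big((1-t)\xi,\ r+t\rho(x),\ \varphi\big),\qquad0\le t\le1,$$
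lie in $\mathcal D_k(R,L+R)$. Let $p^t$ and $F_k(t)$ be their solutions and values. By (23),
$$F_k'(t)=-\tfrac12\langle p^t,\nabla\Xi(x)\rangle+\tfrac12\Xi(p^t)=\tfrac12\mathcal B_\Xi(p^t,x)-\tfrac12\Theta(x).$$
Since $F_k(1)=\Psi_\varphi(r+\nabla\Xi(x))$, integration gives
$$\mathcal P_k(x)-\mathcal P_k(p)=\frac12\int_0^1\mathcal B_\Xi(p^t,x)\,dt.$$

By (21) and duality, $\mathcal B_\Xi(\cdot,x)$ is $C_L$-Lipschitz for $\|\cdot\|_*$ on the convex set $\mathbb H\cap\mathcal Q_I$. It vanishes at $x$, so it is bounded by $C_L$. Lemma 11 gives $\|p^t-p\|_*\le C_L\sqrt t$. Therefore
$$\mathcal B_\Xi(p^t,x)\ge\big(\mathcal B_\Xi(p,x)-C_L\sqrt t\big)_+.$$
Integrating in $t$ proves the lemma. ∎

## 5. Proofs of the theorems

### Proof of Theorem 1

Take a model of size at most $R$. Extend $r$ by zero to negative times, and set
$$r^k_j=\frac k\ell\int_{(j-\ell)/k}^{j/k}r(u)\,du+k^{-1/4}\frac jkI,\qquad0\le j\le k.\tag{25}$$
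Then $(\xi,r^k,\varphi)\in\mathcal D_k(R+D,L)$ for some $L$ independent of $k$, and $r^k\to r$ in $L^1$. Let $p^k$ be the $p$-component of the solution. Along a subsequence, $p^k$ converges in $L^1$ to some $p^*\in\mathcal Q_I$.

Shifting a sequence of bounded total variation by at most $\ell$ indices changes its step path by $O(\ell/k)$ in $L^1$. Hence, uniformly over $x\in\mathbb H\cap\mathcal Q_I$,
$$\|\nabla\Xi(x)-\nabla\xi(x)\|_1+\Big|\Xi(x)-\int_0^1\xi(x)\Big|\le C_L\frac\ell k\longrightarrow0.$$
Passing to the limit in (22) gives $p^*=G_\varphi(r+\nabla\xi(p^*))$. Now approximate any $p\in\mathcal Q_I$ by step paths and pass to the limit in Lemma 12. This gives (1). In particular, $p^*$ is a minimizer.

For $a,b\in\mathbb I$ and $v=a-b$,
$$\mathcal B_\xi(a,b)=\int_0^1(1-t)\,v\cdot\nabla^2\xi(b+tv)v\,dt.$$
If this vanishes, positive semidefiniteness gives $\nabla^2\xi(b+tv)v=0$ for all $t$, and so $\nabla\xi(a)=\nabla\xi(b)$. By (1), every minimizer $p$ therefore satisfies $\nabla\xi(p)=\nabla\xi(p^*)$.

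Conversely, suppose $\nabla\xi(a)=\nabla\xi(b)$. Then $\mathcal B_\xi(a,b)+\mathcal B_\xi(b,a)=0$, and so $\theta(b)-\theta(a)=\mathcal B_\xi(a,b)=0$. Thus every $p$ with $\nabla\xi(p)=\nabla\xi(p^*)$ is a minimizer.

Finally, a minimizer $p$ that satisfies the fixed-point equation obeys
$$p=G_\varphi(r+\nabla\xi(p))=G_\varphi(r+\nabla\xi(p^*))=p^*.\qquad∎$$

The limit $p^*$ does not depend on the subsequence. So the proof shows that, for any data $(\xi,r^k,\varphi)\in\mathcal D_k(R',L)$ with $R',L$ fixed and $r^k\to r$ in $L^1$,
$$p^k\to p^*\ \text{ in }L^1,\qquad F_k\to F.\tag{26}$$

### Proof of Theorem 2

The discretization (25) is an average of translates, so $\|r^k-\tilde r^k\|_{BV}\le\|r-\tilde r\|_{BV}$. The Hölder bound follows from Lemma 11 and (26).

Now let $\varphi=\tilde\varphi$. Integrating (23) along the segment between the two discretized data gives
$$\tilde F_k-F_k=-\frac12\int_0^1\big[\langle p^t,\tilde r^k-r^k\rangle+(\tilde\Xi-\Xi)(p^t)\big]\,dt.$$
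By (21), the bracket is a $Cd$-Lipschitz function of $p^t$ for $\|\cdot\|_*$. By Lemma 11, replacing $p^t$ by $p^0$ costs at most $Cd^{3/2}$. Letting $k\to\infty$ proves the expansion of $F$.

**Sharpness.** Consider the critical Sherrington–Kirkpatrick model in a Gaussian field. That is, $D=1$, $P$ is uniform on $\{\pm1\}$, $\varphi=0$, $\xi(a)=a^2/2$, and $r\equiv\lambda\in[0,1]$.

For a step path $q$ take $q_0=0$, so that $M_0=0$ and $H_k=1-M_k^2$. By (5) and summation by parts, for $s\le j$,
$$\mathbb EH_s\ge\mathbb EH_j=1-G_k+\sum_{i>j}m_{i-1}(G_i-G_{i-1})=1-m_jG_j-\frac1k\sum_{i>j}G_i.$$
Since $(\mathbb EH_s)^2\le T_s\le1$, (4) shows that $G=G_\varphi(q)$ satisfies
$$q(u)\Big(1-G(u)-\int_0^1G\Big)_+^2\le G(u)\le q(u).\tag{27}$$
By $L^1$-continuity, (27) holds almost everywhere for every $q\in\mathcal Q$.

For $\lambda=0$, the upper bound gives
$$\Psi_\varphi(p)=-\frac12\int_0^1\langle G_\varphi(tp),p\rangle\,dt\ge-\frac14\int_0^1p^2.$$
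So $\mathcal P\ge0=\mathcal P(0)$, and $p^*=0$.

For $\lambda>0$, let $y=\int_0^1p^*=\|p^*\|_*$. Apply (27) with $q=\lambda+p^*$ and $G=p^*$, at a point where $p^*(u)\le y$. If $y\le1/4$, we get
$$\frac\lambda4\le\lambda(1-2y)^2\le p^*(u)\big(1-(1-2y)^2\big)\le4y^2.$$
So in all cases $y\ge\sqrt\lambda/4$, while the distance to the model with $\lambda=0$ is $d=\lambda$. ∎

### Proof of Theorem 3

Let $F(\Lambda)$ and $p^*_\Lambda$ be the minimum value and the path of Theorem 1 for $(\xi,r,\varphi_\Lambda)$. In this proof constants may depend on the model, on $Q$, and on the fixed matrices chosen below.

**Step 1: $F$ attains its minimum.** The function $F$ is continuous, and depends only on the projection of $\Lambda$ onto $\mathbb V=\operatorname{span}(\mathcal C-Q)$. Since $\Psi_{\varphi_\Lambda}$ is $\frac12$-Lipschitz in $L^1$, comparison with the zero path gives
$$F(\Lambda)\ge\log\int e^{\Lambda\cdot(\tau\tau^\top-Q)}dP-C,$$
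with $C$ independent of $\Lambda$. Because $Q$ is in the relative interior of $\mathcal C$, the integral $\int(\Lambda\cdot(\tau\tau^\top-Q))_+\,dP$ is positive for $\Lambda\in\mathbb V\setminus\{0\}$. By homogeneity it is at least $c|\Lambda|$ on $\mathbb V$. So $F$ is coercive on $\mathbb V$.

**Step 2: if $\Lambda$ minimizes $F$, then $p^*_\Lambda\le Q$.** Let $b\in\mathbb S_+$ and $\eta=b\cdot(Q-\tau\tau^\top)$. For a strictly increasing step path and every $j$,
$$\mathbb E\int\eta\,d\nu=b\cdot(Q-\mathbb EH_k-G_k)\le b\cdot(Q-G_j).$$
By (8) and (10), the second derivative of $\Psi$ in the direction $\eta$ is bounded independently of $k$. Hence, for $\varepsilon\in[0,1]$,
$$\Psi_{\varphi_{\Lambda-\varepsilon b}}(q)\le\Psi_{\varphi_\Lambda}(q)+\varepsilon\,b\cdot\big(Q-G_{\varphi_\Lambda}(q)(u)\big)+C\varepsilon^2.$$
By approximation and right-continuity, this holds for $q=r+\nabla\xi(p^*_\Lambda)$ and all $u$. Thus
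$$0\le F(\Lambda-\varepsilon b)-F(\Lambda)\le\varepsilon\,b\cdot(Q-p^*_\Lambda(u))+C\varepsilon^2.$$
Dividing by $\varepsilon$ and letting $\varepsilon\to0$ gives $p^*_\Lambda\le Q$.

So the infimum in Theorem 3 is attained and equals $\min F$. If $(\Lambda,p)$ is any minimizer, then $\Lambda$ minimizes $F$, and $\nabla\xi(p)=\nabla\xi(p^*_\Lambda)$ by Theorem 1.

**Step 3: any two minimizers $\Lambda_0,\Lambda_1$ of $F$ give the same path.** Let $\Lambda_t=(1-t)\Lambda_0+t\Lambda_1$ and $\eta=\varphi_{\Lambda_1}-\varphi_{\Lambda_0}$. Fix $\mu\in(0,1]$ and consider the data $(\xi,r^k+\mu\iota,\varphi_{\Lambda_t})$, which have slope at least $\mu$. Write $(q^t,p^t)$ and $f(t)$ for their solutions and values.

By (23), $f'(t)=\partial_\eta\Psi_{\varphi_{\Lambda_t}}(q^t)$. By (8), (24) and (18),
$$f''(t)=\tfrac12\,\mathcal N(\dot q^t,\eta;0,\eta)\ge c\sqrt\mu\,\|\dot p^t\|_*^2.$$
So for $0<\varepsilon<1/2$,
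$$c\,\varepsilon\sqrt\mu\,\|p^\varepsilon-p^{1-\varepsilon}\|_*^2\le\int_0^1\min(t,1-t)f''(t)\,dt=f(0)+f(1)-2f(\tfrac12).$$

Let $k\to\infty$, using (26). The limiting models have $r(u)+\mu uI$ in place of $r(u)$. This changes the value $F$ by at most $C\mu$. By Theorem 2, it changes the path $p^*$ by at most $C\sqrt\mu$ in $\|\cdot\|_*$. By minimality, $F(\Lambda_0)+F(\Lambda_1)-2F(\Lambda_{1/2})\le0$. We conclude that
$$\|p^*_{\Lambda_\varepsilon}-p^*_{\Lambda_{1-\varepsilon}}\|_*\le C\sqrt\mu+C\varepsilon^{-1/2}\mu^{1/4}.$$
Let $\mu\to0$, and then let $\varepsilon\to0$ using Theorem 2. This gives $p^*_{\Lambda_0}=p^*_{\Lambda_1}$. ∎
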